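# On anisotropic type II singularities of the mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a strictly stable, strictly minimizing hypercone with an isolated vertex. For every $k\ge1$ we construct a closed embedded mean curvature flow in Euclidean space which becomes singular at exactly one point, although its tangent flow there is the cylinder $\mathcal C\times\mathbb R^k$. The scale at which the flow resolves the axis of the cylinder can be prescribed, and we compute the blow up speed. We also construct a flow in $\mathbb R^9$, starting from a compactly supported deformation of a hyperplane, whose singularity is modelled on a nonflat entire minimal graph. Both results rest on the reconnection mechanism found by Collot, Merle and Raphaël for the supercritical heat equation.

## 1. Introduction

### 1.1. On singularity models

Let $(M_t)_{t<0}$ be a smooth family of embedded hypersurfaces of $\mathbb R^{N+1}$ solving
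$$\partial_tX=H\nu ,\tag{1.1}$$
and suppose that it becomes singular at the origin at $t=0$. The singularity is described by its *tangent flows*, which are the limits of $|t|^{-1/2}M_t$, and by the smooth *singularity models* seen at smaller scales. A basic problem is to decide which of these limits occur. The known examples fall into two classes.

*Shrinking tangent flows.* Round spheres and cylinders are the classical cases. Lee and Zhao [LZ] proved that every asymptotically conical shrinker arises from a closed flow.

*Static tangent flows.* Velázquez [Ve] constructed flows whose tangent flow is a Simons cone. The curvature blows up faster than $|t|^{-1/2}$, and the singularity model is a leaf of the Hardt–Simon foliation [HS]. These solutions were analysed by Guo and Sesum [GS] and by Stolarski [St], and closed examples were given by Liu [Liu]. In all these works the cone has an isolated vertex and the flow is rotationally symmetric.

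### 1.2. Anisotropic singularities

The next case is that of a cylinder $\mathbf C=\mathcal C\times\mathbb R^k$, which is singular along the axis $\{0\}\times\mathbb R^k$. Fang and Han [FH] recently studied the uniqueness of such tangent flows. The examples available are the products of Velázquez' solutions with $\mathbb R^k$. They are not compact, and they become singular along the whole axis.

More is known in the elliptic setting. Székelyhidi [Sz] constructed minimal hypersurfaces with an isolated singularity and a cylindrical tangent cone. For perturbed ambient metrics, Simon [Si2] and Halavati and Spolaor [HaS] obtained much wilder singular sets, and Tsiamis [Ts] did so for the flow.

We answer two questions about the Euclidean flow which, to our knowledge, were open.

- Can a closed flow have the tangent flow $\mathbf C$ at an isolated singular point?
- Can the failure of the Bernstein theorem [BDG] be seen in a singularity, that is, can a nonflat entire minimal graph be a singularity model?

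Throughout, $\mathcal C\subset\mathbb R^{n+1}$ is a nonflat area minimizing hypercone, smooth away from $0$, which is strictly stable and strictly minimizing in the sense of [HS]. The minimizing quadratic cones are examples [HS, Lin]. The exponent $\alpha$, the leaves $S_\pm$, the function $F$ whose level sets are their dilates, and the polynomial $h$ are defined in (1.2)–(1.6).

**Theorem 1.1 (Isolated cylindrical singularities).** *Let $k\ge1$. Let $P(t,z)$ be a polynomial on $\mathbb R\times\mathbb R^k$ with*
$$P(s^2t,sz)=s^mP(t,z),\qquad m>\alpha,\qquad P>0\ \text{ on }\{t\le0\}\setminus\{(0,0)\}.$$
*There is a smooth mean curvature flow $(M_t)_{-t_0\le t<0}$ of closed embedded hypersurfaces of $\mathbb R^{n+1}\times\mathbb R^k$ with the following properties.*

1. *Singular set: the curvature stays locally bounded away from the origin up to $t=0$. As $t\to0$, $|t|^{-1/2}M_t$ converges to $\mathcal C\times\mathbb R^k$ with multiplicity one, smoothly away from the axis.*

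2. *Reconnection: for some $\kappa'>0$, the points $X=(x,z)\in M_t$ near the origin satisfy*
$$F(x)=h(t,|x|,z)+O\big((|X|^2+|t|)^{\frac{m+\kappa'}2}\big).$$
*With $\lambda(t,z)=P(t,z)^{1/\alpha}$, the hypersurfaces $\lambda(t,z)^{-1}\big(M_t-(0,z)\big)$ converge locally smoothly to $S_+\times\mathbb R^k$ as $(t,z)\to(0,0)$.*

3. *Blow up speed:*
$$\lim_{t\to0}|t|^{\frac m{2\alpha}}\max_{M_t}|A|=\Big(\min_zP(-1,z)\Big)^{-\frac1\alpha}\max_{S_+}|A| .$$

**Theorem 1.2 (An entire minimal graph as a singularity model).** *Let $\mathcal C\subset\mathbb R^8$ be the Simons cone and let $m\ge5$ be odd. There is a smooth mean curvature flow $(M_t)_{-t_0\le t<0}$ of properly embedded copies of $\mathbb R^8$ in $\mathbb R^9$, with $M_{-t_0}$ equal to a hyperplane outside a compact set, which has the following properties.*

1. *Singular set: conclusion 1 of Theorem 1.1 holds with $k=1$.*

2. *Singularity model: there are scales $0<\Lambda(t)\le C|t|^{m/6}$ such that, along a subsequence of any sequence $t_i\to0$, the flows $\Lambda(t_i)^{-1}M_{t_i+\Lambda(t_i)^2s}$ converge locally smoothly to the static graph of a nonaffine entire solution $f_\infty:\mathbb R^8\to\mathbb R$ of the minimal surface equation.*

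*Comments on the results.*

*1. The reconnection.* Collot, Merle and Raphaël [CMR] turned a line singularity of the supercritical heat equation into a point singularity by letting the scale $\lambda$ of a soliton vary along the line. They observed that the tail of the soliton is linear in a power $\lambda^\alpha$. A variation of $\lambda$ of any size is therefore admissible once $\lambda^\alpha$ solves a linear equation. This is the idea on which the present paper is built, with the leaves in place of the solitons.

*2. New speeds.* One may take $P=(|z|^2-t)^\ell$ with $2\ell>\alpha$. The speeds $|t|^{-\ell/\alpha}$ attached to $\mathcal C$ thus occur for closed flows in every higher dimension. No symmetry of $\mathcal C$ or of $P$ is assumed.

*3. The entire graph.* In Theorem 1.2 the polynomial is $P=z(z^2-t)^{(m-1)/2}$. It changes sign, so the flow passes from one side of the foliation to the other, and the entire graph appears where it does so. By the Bernstein theorem, $\mathbb R^9$ is the smallest possible ambient space. The function $f_\infty$ has the symmetries of the solution in [BDG], but we do not prove that the two coincide. One of these symmetries exchanges the two sides of $M_t$, which is why this example is not closed.

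The proof has two inputs.

1. *Barriers in the core.* Slightly bent leaves with a slowly varying scale are strict supersolutions in a thin tube around the axis (Section 3). Barriers of this kind were used for minimal hypersurfaces by Simon [Si1, Si2] and Székelyhidi [Sz]. They replace the spectral analysis near the soliton which is carried out in [CMR].

2. *A linear problem on the exact cylinder.* A crude bound on the flow already makes its distance to the expected profile solve a linear equation on $\mathbf C$ with a small source (Sections 2 and 5). The finitely many unstable modes are then removed by the usual topological argument [Ve, CMR].

### Notations

We write $X=(x,z)\in\mathbb R^{n+1}\times\mathbb R^k$, $r=|x|$ and $N=n+k$. Let $\Sigma$ be the link of $\mathcal C$. Let $\mu_\Sigma$ be the top eigenvalue of $\Delta_\Sigma+|A_\Sigma|^2$ and $\varphi>0$ a corresponding eigenfunction. Strict stability means that $\mu_\Sigma<(n-2)^2/4$. We define $\gamma$ and $\alpha$ by
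$$\gamma(n-2-\gamma)=\mu_\Sigma,\qquad 0<\gamma<\tfrac{n-2}2,\qquad\alpha=1+\gamma .\tag{1.2}$$
For the Simons cone in $\mathbb R^8$ we have $\gamma=2$ and $\alpha=3$, and we take $\varphi=1$.

The *graph* of a function $u$ on $\mathbf C$ is the set of points $\big(\cos(u/r)\,x+r\sin(u/r)\,\nu,\ z\big)$. This convention preserves $r$ and $z$. Let $L=\Delta_{\mathbf C}+|A|^2$. For graphs, (1.1) is a quasilinear parabolic equation
$$\partial_tu=Lu+Q,\qquad|Q|\le Cr^{-1}\big(|u|/r+|\nabla u|+r|\nabla^2u|\big)^2,\tag{1.3}$$
where the bound holds as long as the bracket is small.

We use the following results of Hardt and Simon [HS, Theorems 2.1 and 3.2]. Each of the two components of $\mathbb R^{n+1}\setminus\mathcal C$ contains a smooth minimal hypersurface $S_\pm$ which meets every ray of that component once and transversally. Every area minimizing boundary contained in that component is a dilate of $S_\pm$. After a dilation, $S_\pm$ is, outside a compact set, the graph of
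$$\pm r^{-\gamma}\varphi+O(r^{-\gamma-\epsilon_0}),\qquad0<\epsilon_0\le1,\tag{1.4}$$
with the corresponding bounds on all derivatives.

Set $F=\pm\lambda^\alpha$ on $\lambda S_\pm$ and $F=0$ on $\mathcal C$. Normals point towards increasing $F$. By (1.4), $|F|$ is comparable to $r^\gamma\operatorname{dist}(x,\mathcal C)$, and at a point of small height $u$,
$$F=r^\gamma\varphi^{-1}u\,\big(1+O(|u/r|^{\epsilon_0/\alpha})\big).\tag{1.5}$$

With $d=n-2\gamma$, put
$$h=\sum_{j\ge0}\frac{r^{2j}(\partial_t-\Delta_z)^jP}{4^j\,j!\,\frac d2(\frac d2+1)\cdots(\frac d2+j-1)},\qquad U=r^{-\gamma}\varphi\,h .\tag{1.6}$$
Then $h|_{r=0}=P$ and $\partial_th=\partial_r^2h+\frac{d-1}r\partial_rh+\Delta_zh$. The last equation says that $\partial_tU=LU$.

For $t\le0$ we use the weights
$$\rho=(|X|^2-t)^{1/2},\qquad\varrho=(|z|^2-t)^{1/2},\qquad\varepsilon=\rho^\vartheta,\qquad\vartheta=\tfrac m\alpha-1>0 .$$
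The expected size of the core is $\rho\varepsilon=\rho^{m/\alpha}$. We also use
$$\mathcal T=\{r\le\rho\varepsilon^{1/8}\},\qquad\zeta=\frac r{\rho\varepsilon^{1/2}} .$$
In the tube $\mathcal T$ we have $\varrho/\rho\to1$ as $\rho\to0$. Finally, $\chi$ is a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

## 2. Linear estimates on the cylinder

### 2.1. The renormalized operator

Let $Y=X/\sqrt{-t}$, $y=x/\sqrt{-t}$ and $\tau=-\log(-t)$. If $\partial_tv-Lv=f$, then $V(\tau,Y)=v(t,X)$ solves
$$\partial_\tau V+\mathcal LV=|t|f,\qquad\mathcal L=-L+\tfrac12Y\cdot\nabla .\tag{2.1}$$
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbf C,e^{-|Y|^2/4})$. Let $q$ be the quadratic form of $\mathcal L$, and let $\mathcal H$ be the completion of the smooth functions with compact support off the axis for the norm
$$\|\phi\|_{\mathcal H}^2=\|\nabla\phi\|^2+\|\phi/|y|\|^2+\||Y|\phi\|^2 .$$

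**Lemma 2.1 (Coercivity).** *We have $q(\phi)+C\|\phi\|^2\ge c\|\phi\|_{\mathcal H}^2$ on $\mathcal H$. The Friedrichs extension of $\mathcal L$ has compact resolvent.*

*Proof.* With $\tilde\phi=\phi e^{-|Y|^2/8}$,
$$q(\phi)=\int|\nabla\tilde\phi|^2-|A|^2\tilde\phi^2+\Big(\frac{|Y|^2}{16}-\frac N4\Big)\tilde\phi^2 .$$
By the radial Hardy inequality and the definition of $\mu_\Sigma$, the first two terms are at least $\big(\frac{(n-2)^2}4-\mu_\Sigma\big)\int|y|^{-2}\tilde\phi^2$. Since $|A|\le C/|y|$, they also control $\int|\nabla\tilde\phi|^2$. This proves the inequality. The weights $|y|^{-2}$ and $|Y|^2$ prevent concentration at the axis and at infinity, so $\mathcal H$ embeds compactly in $L^2$ by Rellich's theorem. ∎

We now fix $\sigma$ and $\kappa$ with
$$0<\sigma<\min\Big\{\frac18,\ \epsilon_0,\ \frac{n-2}2-\gamma\Big\},\qquad\frac{\sigma\vartheta}4<\kappa<\frac{\sigma\vartheta}3,\tag{2.2}$$
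such that $\mu=\frac12(m+\kappa-\gamma)$ is not an eigenvalue of $\mathcal L$. We set
$$\beta=\gamma+\sigma,\qquad W=\rho^{m+\kappa}r^{-\gamma}(\rho/r)^\sigma .$$
The weight $W$ is $e^{-\mu\tau}$ times a function of $Y$. Since $\gamma<\beta<\frac{n-2}2$,
$$L(r^{-\beta}\varphi)=-c_\beta r^{-\beta-2}\varphi,\qquad c_\beta>0 .\tag{2.3}$$
Let $e_1,\dots,e_I$ be an orthonormal basis of eigenfunctions for the eigenvalues $\mu_j<\mu$. We write $b_j(\tau)=\langle V(\tau),e_j\rangle$ and $b=(b_1,\dots,b_I)$.

### 2.2. The pointwise bound

**Proposition 2.2.** *Let $v$ be smooth on $\mathbf C\times[-t_0,t_1]$, where $t_1<0$, with compact support off the axis. Assume that*
$$|\partial_tv-Lv|\le\eta\,r^{-2}W\ \ (0<\eta\le1),\qquad|v(-t_0)|\le C_0W,\qquad|b(\tau)|\le e^{-\mu\tau}.$$
*Then, with $C$ independent of $t_0$, $t_1$ and $\eta$,*
$$|v|\le CW,\qquad|\dot b_j+\mu_jb_j|\le C\eta\,e^{-\mu\tau}.\tag{2.4}$$

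*Proof.* **Step 1. $L^2$ bound.** Let $f=\partial_tv-Lv$. Since $2\beta+2<n$, we have $\|W/|y|\|=Ce^{-\mu\tau}$. Hence
$$|\langle|t|f,\phi\rangle|\le C\eta e^{-\mu\tau}\|\phi\|_{\mathcal H}.$$
Taking $\phi=e_j$ in (2.1) gives the second bound in (2.4).

Let $V^\perp=V-\sum b_je_j$. By Lemma 2.1 and the spectral gap above $\mu$,
$$q(V^\perp)\ge\mu\|V^\perp\|^2+c\|V^\perp\|_{\mathcal H}^2 .$$
Therefore $\frac d{d\tau}\|e^{\mu\tau}V^\perp\|^2\le-c\|e^{\mu\tau}V^\perp\|^2+C$, and so $\|V\|\le Ce^{-\mu\tau}$. Local parabolic estimates, which hold up to the initial time, now give
$$|v|\le C_RW\quad\text{on }\ \mathcal K_R=\{|y|\ge1/R,\ |Y|\le R\}.\tag{2.5}$$

**Step 2. Maximum principle.** For $B\ge2$ let
$$\overline W=\rho^{m+\kappa+\sigma}e^{Bt/\rho^2}r^{-\beta}\varphi .$$
This function is comparable to $W$, because $|t|\le\rho^2$. We have $\partial_t(t/\rho^2)=|X|^2/\rho^4$. Using (2.3), and Young's inequality for the cross term, we obtain
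$$\frac{(\partial_t-L)\overline W}{\overline W}\ge\frac{c_\beta}{2r^2}-\frac{C_1}{\rho^2}\Big(1+\frac{B|t|}{\rho^2}\Big)^2+\frac{B|X|^2}{\rho^4},$$
with $C_1$ independent of $B$. Fix $B=8C_1+2$. Where $B|t|\le\rho^2$, the third term dominates the second. Elsewhere $|Y|\le\sqrt B$, and the second term is at most half of the first if $|y|\le1/R$ with $R$ large. Thus, for a large fixed $R$,
$$(\partial_t-L)\overline W\ge\tfrac14c_\beta r^{-2}\overline W\quad\text{outside }\mathcal K_R .$$

The function $v/\overline W$ attains its maximum. Suppose that the maximum is positive and is attained outside $\mathcal K_R$ at a time $t>-t_0$. At that point $f\ge(v/\overline W)(\partial_t-L)\overline W$, so $v/\overline W\le C$. In the other cases we use (2.5) or the initial bound. The same argument applies to $-v$. ∎

## 3. The reconnected leaves

### 3.1. Bending a leaf

Let $S$ be $S_+$ or $S_-$, and let $L_S$ be its Jacobi operator. The dilation field $j=|x\cdot\nu|$ satisfies $L_Sj=0$. It is positive, and it is comparable to $r^{-\gamma}$ by (1.4).

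**Lemma 3.1.** *There is a smooth function $\psi>0$ on $S$, equal to a multiple of $r^{-\beta}\varphi$ near infinity, such that $L_S\psi\le-cr^{-\beta-2}$.*

*Proof.* Transplant $r^{-\beta}\varphi$ to the end of $S$. By (2.3) and (1.4), $L_S(r^{-\beta}\varphi)\le-cr^{-\beta-2}$ for $r\ge R_0$. The quotient $\xi=r^{-\beta}\varphi/j$ tends to $0$ at infinity.

Choose a smooth, concave, nondecreasing function $g$ with $g(s)=s$ near $0$, which is constant on a neighbourhood of $[\min_{r=R_0}\xi,\infty)$. Then $\psi_1=jg(\xi)$ extends to $\{r\le R_0\}$ as a multiple of $j$, and for $r\ge R_0$,
$$L_S\psi_1=g'(\xi)L_S(r^{-\beta}\varphi)+jg''(\xi)|\nabla\xi|^2 .$$
Hence $L_S\psi_1\le0$ on $S$, and $L_S\psi_1\le-cr^{-\beta-2}$ for $r\ge R_1$ if $R_1$ is large.

Since $j>0$, the Dirichlet problem $L_S\psi_0=-1$ on $S\cap\{r<3R_1\}$ has a nonnegative solution. We take $\psi=C_2\psi_1+(1-\chi(r/R_1))\psi_0$ with $C_2$ large. ∎

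For $\lambda>0$ and small $\delta>0$, let
$$S^{\lambda,\delta}=\lambda\,\{x+\delta\psi(x)\nu(x):x\in S\}.$$
Since $\psi\le Cj$, we have $F=\pm\lambda^\alpha(1+O(\delta))$ on $S^{\lambda,\delta}$. By Lemma 3.1, its mean curvature satisfies
$$H\le-c\,\delta\,\lambda^\alpha r^{-\gamma-2}(\lambda/r)^\sigma .\tag{3.1}$$

### 3.2. The barrier

From now on $\delta=\varrho^{\sigma\vartheta/16}$. The parabolic boundary of $\mathcal T\cap B_{\rho_0}$ consists of its parts $t=-t_0$, $r=\rho\varepsilon^{1/8}$ and $|X|=\rho_0$.

**Proposition 3.2 (Trapping in the tube).** *Let $\Theta(t,z)$ be smooth and nowhere zero on $\{t\le0\}\setminus\{(0,0)\}$, with $\Theta(s^2t,sz)=s^m\Theta(t,z)$. Let $\rho_0$ be small and $t_0\le\rho_0^2$. Suppose that a smooth, properly embedded flow on $[-t_0,t_1]$, $t_1<0$, satisfies*
$$F\le\Theta+\delta\varrho^m$$
*on the parabolic boundary of $\mathcal T\cap B_{\rho_0}$. Then it satisfies $F\le\Theta+C\delta\varrho^m$ in $\mathcal T\cap B_{\rho_0}$, where $C$ depends only on $\mathcal C$ and $\Theta$. The analogous statement holds for lower bounds.*

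*Proof.* Let $S$ be the leaf with the sign of $\Theta$, and put
$$\lambda(t,z)=|\Theta+C_3\delta\varrho^m|^{1/\alpha},\qquad\Gamma_t=\bigcup_zS^{\lambda(t,z),\delta(t,z)}\times\{z\}.$$
For a large fixed $C_3$ we have $\Theta+2\delta\varrho^m\le F\le\Theta+C\delta\varrho^m$ on $\Gamma_t$. The flow therefore lies strictly below $\Gamma_t$ on the parabolic boundary. It cannot touch $\Gamma_t$ in the interior if the normal velocity $\mathcal V$ of $\Gamma_t$ satisfies $\mathcal V>H$ in $\mathcal T\cap B_{\rho_0}$. We check this inequality.

Fix a point $(t_*,x_*,z_*)$ of $\Gamma$, and let $S_*$ be the slice through it, with mean curvature $H_*$. Near $x_*$, the hypersurfaces $S^{\lambda,\delta}$ with nearby parameters are normal graphs over $S_*$. The first and second derivatives of their height with respect to $(\log\lambda,\delta)$ are
$$O(\lambda^\alpha r^{-\gamma}).\tag{3.2}$$
This follows from (1.4) for $r\gg\lambda$, and from compactness for $r\le C\lambda$. The bound (3.2) is the geometric form of the cancellation of [CMR]: a dilation moves a distant point of the leaf by $\lambda^\alpha r^{-\gamma}$, and not by $r$.

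Consequently $\Gamma$ is locally a graph over $S_*\times\mathbb R^k$ of a function $g$ with $g(t_*,\cdot,z_*)=0$. Each $z$ derivative of $(\log\lambda,\delta)$ costs $\varrho^{-1}$, and a time derivative costs $\varrho^{-2}$. So at our point
$$|\partial_tg|+|\nabla_z^2g|\le C\lambda^\alpha r^{-\gamma}\varrho^{-2}.$$
The induced metric there is block diagonal in $(x,z)$, so mixed derivatives do not enter $H$. With (3.1) we get
$$\sqrt{1+|\nabla_zg|^2}\,(\mathcal V-H)\ge-H_*-|\partial_tg|-C|\nabla_z^2g|\ge\lambda^\alpha r^{-\gamma-2}\Big(c\,\delta\Big(\frac\lambda r\Big)^\sigma-C\frac{r^2}{\varrho^2}\Big).$$
In $\mathcal T$ we have $\delta(\lambda/r)^\sigma\ge c\varepsilon^{2\sigma}$ and $r^2/\varrho^2\le C\varepsilon^{1/4}$. Since $\sigma<\frac18$, the right side is positive when $\rho_0$ is small. Lower bounds follow by reversing the orientation. ∎

## 4. Setting up the bootstrap argument

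We treat the two theorems together.

*Case A* is the setting of Theorem 1.1.

*Case B* is that of Theorem 1.2. Here $x=(x',x'')\in\mathbb R^4\times\mathbb R^4$, $\mathcal C=\{|x'|=|x''|\}$, $F>0$ where $|x'|>|x''|$, and
$$P=z(z^2-t)^{(m-1)/2},\qquad\partial_zP\ge\varrho^{m-1}.$$
All hypersurfaces are invariant under $O(4)\times O(4)$ and under $(x',x'',z)\mapsto(x'',x',-z)$. Accordingly, all functions on $\mathbf C$ depend only on $(r,z)$ and are odd in $z$, and Section 2 is applied within this class. We put $J=-\nu\cdot e_z$. We fix $c_0\in(0,\frac12)$ such that $\partial_zh\ge c\rho^{m-1}$ for $r\le2c_0\rho$.

The constants are chosen in the following order: $K_0$ large, $D$ large, $\rho_0$ small, $t_0$ small.

### 4.1. The initial data

Choose smooth functions $\tilde e_j$ with compact support off the axis such that $\langle\tilde e_i,e_j\rangle=\delta_{ij}$. Consider the model hypersurface $\{\Phi(x)=P(-t_0,z)\}$, where
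$$\Phi=F\ \text{ in Case A},\qquad\Phi=\tfrac12(|x'|^2-|x''|^2)(r^2+t_0^m)^{1/2}\ \text{ in Case B}.$$
For $D_0$ large it is, in $\{r\ge D_0\rho\varepsilon,\ \zeta\le1\}$, the graph of a function $u_{\rm mod}$. In Case B we have explicitly
$$u_{\rm mod}=\frac r2\arcsin\frac{2P}{r^2\sqrt{r^2+t_0^m}},$$
and this formula remains valid for $\zeta\ge1$.

Let $a\in\mathbb R^I$ with $|a|\le1$. Inside $B_{4\rho_0}$, we define $M^a$ to be the model in $\{\zeta\le\frac12\}$, and in $\{\zeta\ge\frac12\}$ the graph of
$$u_0=(1-\chi(2\zeta))\,u_{\rm mod}+\chi(2\zeta)\,U(-t_0)+t_0^\mu\sum_ja_j\tilde e_j\big(X/\sqrt{t_0}\big).\tag{4.1}$$

We complete $M^a$ as follows.

- In Case A we use the same definition in $B_{5\rho_0}$. We intersect one side of the hypersurface with a ball of radius between $4\rho_0$ and $5\rho_0$, whose boundary is transverse to the hypersurface obtained for $t_0=0$, and we round the corner.

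- In Case B we deform $u_0$ back to $u_{\rm mod}$ in $B_{5\rho_0}\setminus B_{4\rho_0}$. We continue with the hypersurface
$$(1-\chi(r))\Phi(x)=P(-t_0,z)+\chi(2r)z .$$
This is the graph of a compactly supported function on $\mathbb R^8$, and $M^a$ is isotopic to it. For $t_0=0$ its defining function still has nonzero gradient on the hypersurface, except at the origin.

In both cases, as $t_0\to0$, $M^a$ converges smoothly away from the origin, uniformly in $a$, to a hypersurface $M_*$.

**Lemma 4.1 (Bounds on the data).** *The following hold in $B_{4\rho_0}$, with constants depending only on $\mathcal C$, $P$ and the choices in (2.2).*

(i) *The area ratios of $M^a$ are bounded, and $|F|\le\frac12K_0\rho^m$ on $M^a$.*

(ii) *In $\{r\ge D_0\rho\varepsilon\}$, $M^a$ is a graph with $r^j|\nabla^ju_0|\le C_j\rho^mr^{-\gamma}$ for all $j\ge0$.*

(iii) *In Case A, $|F-P|\le C\varepsilon^{\sigma/2}\rho^m$ on $M^a\cap\mathcal T$.*

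(iv) *In Case B, $J>0$ on $M^a\cap\{r\le c_0\rho\}$.*

*Proof.* The last term of (4.1) is supported where $r\sim\rho\sim\sqrt{t_0}$. It is smaller than $\rho^mr^{-\gamma}$ by a factor $O(t_0^{\kappa/2})$, and the same holds for its derivatives at that scale. By (1.4) and (1.6),
$$r^\gamma\varphi^{-1}u_{\rm mod}=P+O\big((\rho\varepsilon/r)^{\epsilon_0}\rho^m\big),\qquad h=P+O(r^2\rho^{m-2}),$$
with the corresponding bounds on derivatives. Together with (1.5), this gives (ii), (iii) and the bound on $F$.

On the model of Case B, $J$ has the sign of $\partial_zP$. On the graph of $u_0$ it has the sign of $\partial_zu_0$. Since $|\partial_z\zeta|\le C/\rho$ for $\zeta\le1$, we have
$$r^2\partial_zu_0=\partial_zh+o(\rho^{m-1})\quad\text{as }\rho_0\to0 .$$
This proves (iv).

It remains to bound the area ratios of the model. In Case A its slices are leaves and its slope in $z$ is small, so the coarea formula applies. In Case B its equation is strictly monotone in each of $|x'|$, $|x''|$ and $z$. The reduced surface in these three variables is thus a graph over each coordinate plane, and has area $O(s^2)$ in any ball of radius $s$. Each orbit of $O(4)\times O(4)$ has measure $O(s^6)$ in such a ball. ∎

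Let $M_t$ be the flow with $M_{-t_0}=M^a$. In Case B we work with flows of bounded curvature, for which existence and uniqueness are given by [EH, CY]. Two standard facts hold for as long as the flow is smooth.

**(S1)** By pseudolocality [CY] and interior estimates [EH], outside $B_{\rho_0/2}$ the hypersurface $M_t$ is a normal graph over $M_*$. Its height tends to $0$ in every $C^j$ as $t_0\to0$, uniformly in $t<0$ and in $a$.

**(S2)** By Lemma 4.1(i) and the localized monotonicity formula [E], the area ratios of $M_t$ in $B_{2\rho_0}$ are bounded independently of $D$, $\rho_0$, $t_0$ and $a$.

### 4.2. Bootstrap

We enlarge $K_0$ so that $|h|\le\frac12K_0\rho^m$. We say that the flow is *trapped* on a time interval starting at $-t_0$ if it is smooth there and the following three conditions hold.

- Confinement:
$$|F|\le3K_0\rho^m\quad\text{on }M_t\cap B_{3\rho_0}.\tag{4.2}$$

- Graphicality: in $\{r\ge D\rho\varepsilon\}\cap B_{3\rho_0}$, $M_t$ is the graph of a function $u$ with
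$$|\nabla u|\le1 .\tag{4.3}$$

- Control of the unstable modes: the projections $b$ of
$$v=\big(1-\chi(|X|/\rho_0)\big)\chi(\zeta)\,(u-U)$$
satisfy
$$|b(\tau)|\le e^{-\mu\tau}.\tag{4.4}$$

At the initial time, $v$ is the last term of (4.1). Hence $e^{\mu\tau}b=a$ at that time, and the three conditions hold.

**Proposition 4.2 (Bootstrap).** *For some $a$ with $|a|\le1$, the flow is trapped on $[-t_0,0)$.*

The proof is completed in Section 5.3. Until then we consider a flow on an interval where it is trapped.

### 4.3. Estimates in the graphical region

**Lemma 4.3.** *If $D$ is large, then $M_t$ is a graph in $\{r\ge\frac12D\rho\varepsilon\}\cap B_{3\rho_0}$, and there*
$$r^j|\nabla^ju|\le C_j\,\rho^mr^{-\gamma},\qquad j\ge0,\tag{4.5}$$
*with $C_j$ independent of $D$, $\rho_0$ and $t_0$. In particular $|\nabla u|\le CD^{-\alpha}\le\frac12$.*

*Proof.* Outside $B_{\rho_0/2}$ this follows from (S1) and Lemma 4.1. Let $X_0=(x_0,z_0)\in\mathbf C\cap B_{\rho_0/2}$ satisfy $r_0=|x_0|\ge\frac12D\rho\varepsilon$ at time $t$. We consider the flow for times in $[\max\{-t_0,t-r_0^2\},t]$, in an open set $O$ chosen as follows, with $c>0$ small and fixed.

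- If $r_0\le c\rho$, take $O=\{r_0/2<r<8r_0,\ |z-z_0|<r_0\}$. Then $\rho$ is nearly constant on this space-time region, so (4.3) applies in $O\cap\{r>4r_0\}$.

- If $r_0>c\rho$, take $O=B_{cr_0}(X_0)$. Since $\rho_0$ is small, (4.3) applies in all of $O$.

After rescaling by $r_0$, the bound (4.2) places the flow within $O(D^{-\alpha})$ of $\mathbf C$. By (S2) and Lemma 4.1(ii), Lemma A.1 applies to any sequence of such configurations with $D\to\infty$. So for $D$ large, the rescaled flow is a graph with small $C^4$ norm in a parabolic neighbourhood of $(t,X_0)$ of definite size.

There (1.3) can be written as a homogeneous linear equation for $u$ with controlled coefficients. Moreover $|u|\le C\rho^mr^{-\gamma}$ by (4.2) and (1.5). The Schauder estimates give (4.5). If the neighbourhood reaches the initial time, we also use Lemma 4.1(ii). ∎

## 5. Closing the bootstrap

### 5.1. Improved confinement

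**Lemma 5.1.** *We have*
$$|u-U|\le CW\quad\text{in }\{\zeta\ge2\}\cap B_{\rho_0},\qquad|\dot b_j+\mu_jb_j|\le C\eta\,e^{-\mu\tau},\tag{5.1}$$
*where $\eta$ can be made arbitrarily small by taking $\rho_0$, and then $t_0$, small.*

*Proof.* The function $v$ has compact support off the axis. Since $\partial_tU=LU$, the source $\partial_tv-Lv$ consists of three terms.

*The nonlinear term.* On the support of $v$ we have $r\ge\rho\varepsilon^{1/2}$. By (1.3) and (4.5),
$$|Q|\le C\rho^mr^{-\gamma-2}(\rho\varepsilon/r)^\alpha\le C\varepsilon^{\alpha/2}\rho^{-\kappa}\,r^{-2}W .$$

*The inner cut-off.* This term is supported in $\{1\le\zeta\le2\}$, where $\rho/r\sim\varepsilon^{-1/2}$. By (4.5) it is at most
$$C\rho^mr^{-\gamma-2}\le C\varepsilon^{\sigma/2}\rho^{-\kappa}\,r^{-2}W .$$

*The outer cut-off.* This term is supported in $\{\zeta\ge1,\ \rho_0\le|X|\le2\rho_0\}$, where $u_0=U(-t_0)$. By (S1) it tends to $0$ uniformly as $t_0\to0$.

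By (2.2), $\varepsilon^{\sigma/2}\rho^{-\kappa}\le\varepsilon^{\sigma/6}$, which is small. Also $|v(-t_0)|\le CW$. We conclude by Proposition 2.2 and (4.4). ∎

**Lemma 5.2.** *We have $|F|\le2K_0\rho^m$ on $M_t\cap B_{3\rho_0}$. In Case A we have in addition*
$$|F-h|\le C\varepsilon^{\sigma/16}\rho^m\quad\text{on }M_t\cap B_{\rho_0}.\tag{5.2}$$

*Proof.* For $r\ge\rho\varepsilon^{1/8}$ we have $\rho^\kappa(\rho/r)^\sigma\le\varepsilon^{\sigma/8}$ by (2.2), and $|u/r|^{1/\alpha}\le C\varepsilon^{7/8}$ by (4.5). So (5.1) and (1.5) give
$$|F-h|\le C\varepsilon^{\sigma/8}\rho^m\quad\text{on }M_t\cap B_{\rho_0}\cap\{r\ge\rho\varepsilon^{1/8}\}.\tag{5.3}$$
For $|X|\ge\rho_0$, (S1) and Lemma 4.1 give $|F|\le K_0\rho^m$. It follows that $|F|\le K_0\varrho^m$ on the parabolic boundary of $\mathcal T\cap B_{\rho_0}$. Proposition 3.2 with $\Theta=\pm K_0\varrho^m$ proves the first claim.

In $\mathcal T$ we have $|h-P|\le C\varepsilon^{1/4}\rho^m$. In Case A, it follows from (5.3), Lemma 4.1(iii) and (S1) that $|F-P|\le\delta\varrho^m$ on the parabolic boundary. Proposition 3.2 with $\Theta=P$ gives (5.2). ∎

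### 5.2. Regularity of the core

**Lemma 5.3 (Case A).** *On $M_t\cap B_{\rho_0/2}$ we have $|A|\le C/(r+\varrho^{m/\alpha})$.*

*Proof.* For $r\ge D\rho\varepsilon$ this follows from (4.5). For the remaining region, take any sequence of trapped flows with $\rho_0\to0$, and points $(t_i,x_i,z_i)$ on them with $r\le D\rho\varepsilon$. Rescale parabolically about $(t_i,0,z_i)$ by $\lambda_i=P(t_i,z_i)^{1/\alpha}$.

Since $\lambda_i/\varrho(t_i,z_i)\to0$, both $P/\lambda_i^\alpha$ and $h/\lambda_i^\alpha$ tend to $1$ on bounded rescaled sets. By (5.2), the distance of the rescaled flows to $S_+\times\mathbb R^k$ tends to zero locally uniformly. Far from the axis they are single graphs of small slope, by (4.5). If the initial time stays within bounded rescaled distance, the rescaled data converge smoothly to $S_+\times\mathbb R^k$ by construction.

Lemma A.1 now gives smooth convergence to $S_+\times\mathbb R^k$. Hence $\lambda_i|A|\le2\max_{S_+}|A|$ at our points for large $i$. The claim follows for $\rho_0$ small. ∎

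**Lemma 5.4 (Case B).** *In $\mathcal U=\{r\le c_0\rho\}\cap B_{\rho_0}$ we have*
$$J>0,\qquad|H|\le C|t|^{-1/2}J,\tag{5.4}$$
*where $C$ may depend on the flow. If the flow is trapped on $[-t_0,t^*)$, then its curvature is bounded near every point $(t^*,X_1)\ne(0,0)$.*

*Proof.* Near $\{r=c_0\rho\}$ we have $|u-U|\le C\rho^{m-2+\kappa}$ by (5.1), and $|\nabla^2(u-U)|\le C\rho^{m-4}$ by (4.5). Interpolation gives $|\nabla(u-U)|\le C\rho^{m-3+\kappa/2}$. Close to $|X|=\rho_0$ we use (S1) instead. By the choice of $c_0$ and (4.5),
$$J\ge c\rho^{m-3},\qquad|H|\le C\rho^{m-4}\qquad\text{on }\{r=c_0\rho\}.\tag{5.5}$$
On the parts $t=-t_0$ and $|X|=\rho_0$ of the parabolic boundary of $\mathcal U$, $J$ has a positive lower bound and $H$ is bounded, by Lemma 4.1(iv) and (S1).

Both $J$ and $H$ solve $(\partial_t-\Delta-|A|^2)w=0$ along the flow. The maximum principle first gives $J>0$. We then apply it on $[-t_0,t]$ to $C|t|^{-1/2}J\pm H$, with $t$ frozen in the coefficient. Since $\rho\ge|t|^{1/2}$ on that interval, this gives (5.4).

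In particular $(\partial_t-\Delta)J\ge0$ in $\mathcal U$. If $t^*<0$, it follows that $J\ge c>0$ in $\mathcal U$.

If $t^*=0$ and $X_1\ne0$, let $R=|X_1|/2$ and $t_1=\max\{-t_0,-R^2/(4N)\}$. The function
$$\omega=R^2-|X-X_1|^2-2N(t-t_1)$$
solves $(\partial_t-\Delta)\omega=0$ along the flow. For $t\ge t_1$ it is nonpositive outside $B_R(X_1)$. Inside this ball $\rho\ge R$. So, by (5.5), $J\ge c\,\omega$ on the parabolic boundary of $\mathcal U\cap\{t\ge t_1\}$ for some $c>0$, and hence also in its interior. Since $\omega(0,X_1)\ge R^2/2$, the function $J$ is bounded below near $(0,X_1)$.

The interior estimate of Ecker and Huisken [EH, Theorem 3.1] bounds the curvature wherever $J$ is bounded below. Points outside the interior of $\mathcal U$ are covered by (4.5) and (S1). ∎

### 5.3. Proof of Proposition 4.2

Let $t^*(a)$ be the supremum of the times up to which the flow is trapped. Suppose that $t^*(a)<0$ for all $|a|\le1$.

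By (S1) and Lemmas 5.3 and 5.4, the curvature is bounded up to $t^*(a)$, so the flow continues smoothly past this time. Lemmas 4.3 and 5.2 strictly improve (4.2) and (4.3), which therefore persist for a short time. Hence (4.4) is an equality at $t^*(a)$. At any time where it is an equality, (5.1) gives
$$\frac12\frac d{d\tau}|e^{\mu\tau}b|^2\ge\min_j(\mu-\mu_j)-C\eta>0 .$$
Thus the exit is transverse. By continuous dependence on the data, $t^*(a)$ is continuous in $a$, and $t^*(a)=-t_0$ when $|a|=1$.

The map which sends $a$ to the value of $e^{\mu\tau}b$ at time $t^*(a)$ is then a continuous retraction of the closed unit ball onto its boundary. This contradicts Brouwer's theorem. ∎

## 6. Proof of the theorems

Let $M_t$ be the flow given by Proposition 4.2. By (S1) and Lemmas 5.3 and 5.4, its curvature is locally bounded away from the origin up to $t=0$.

Since $m>\alpha$, (4.2) and (4.5) show that $|t|^{-1/2}M_t$ converges to $\mathbf C$ smoothly and with multiplicity one away from the axis. By (S2), no area concentrates on the axis. This proves conclusion 1 of both theorems.

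### 6.1. Proof of Theorem 1.1

The expansion in conclusion 2 is (5.2), with $\kappa'=\sigma\vartheta/16$. The compactness argument of Lemma 5.3 applies equally to our fixed flow along any sequence $(t_i,z_i)\to(0,0)$. It gives the convergence to $S_+\times\mathbb R^k$.

By Lemma 5.3, $|t|^{m/(2\alpha)}|A|$ is small unless $r\le C|t|^{m/(2\alpha)}$ and $|z|\le C|t|^{1/2}$. In that region conclusion 2 applies, and $\lambda(t,z)=|t|^{m/(2\alpha)}P(-1,z/\sqrt{|t|})^{1/\alpha}$. Conclusion 3 follows. ∎

### 6.2. Proof of Theorem 1.2

**Step 1. The graph function.** The cylinder $\{r\le c_0|t|^{1/2},\ |z|\le\rho_0/2\}$ is contained in $\mathcal U$. By (S1), its top and bottom lie on opposite sides of $M_t$. Since $J>0$, every vertical segment in it crosses $M_t$ exactly once. So $M_t$ is given there by $z=f(t,x)$, for $|x|\le c_0|t|^{1/2}$, and (5.4) reads
$$|\partial_tf|\le C|t|^{-1/2}.\tag{6.1}$$
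By symmetry, $f(t,x',x'')=-f(t,x'',x')$, $f=0$ on $\mathcal C$, and $\nabla f(t,0)=0$.

We claim that $f\ge0$ in the sector $\mathcal S=\{|x'|>|x''|\}$. At the initial time, and on $r=c_0|t|^{1/2}$, the hypersurface meets $\{z=0\}$ exactly along $\mathcal C$, because the model and the height $u$ are odd in $z$. At these places the points $(x,0)$ with $x\in\mathcal S$ lie on the side into which $\nu$ points, which is the lower side. Hence $f\ge0$ on the parabolic boundary of the sector, and the maximum principle proves the claim.

**Step 2. The scale.** Let $\Lambda(t)$ be the largest radius, at most $c_0|t|^{1/2}$, such that $|\nabla f(t,\cdot)|\le1$ on $B_{\Lambda(t)}$. We apply (4.2) at the point of the graph with $|x'|=\Lambda$ and $x''=0$. This gives $\Lambda^3\le C|t|^{m/2}$. As $m>3$, we have $\Lambda=o(|t|^{1/2})$, and so $\max_{B_\Lambda}|\nabla f|=1$ for $t$ near $0$.

Given $t_i\to0$, put $\Lambda_i=\Lambda(t_i)$ and
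$$f_i(s,x)=\Lambda_i^{-1}f(t_i+\Lambda_i^2s,\Lambda_ix).$$
These functions solve the graphical flow on domains which exhaust $\mathbb R\times\mathbb R^8$. By (6.1), locally uniformly,
$$\partial_sf_i\to0,\qquad\mathcal M(f_i):=\operatorname{div}\frac{\nabla f_i}{\sqrt{1+|\nabla f_i|^2}}\to0 .\tag{6.2}$$

**Step 3. Local boundedness.** We show that the functions $f_i=f_i(0,\cdot)$ are locally uniformly bounded. If they are not, then by symmetry $f_i(x_i)\to+\infty$ along a subsequence, for some bounded sequence $x_i$.

By (6.2) and calibration, the subgraphs of the $f_i$ are almost minimizers of perimeter, with an error tending to $0$. We use the compactness, density and regularity theorems for almost minimizers [Ma, Chapters 21 and 26]. A subsequence converges to a perimeter minimizing subgraph $E\subset\mathbb R^9$, and the boundaries converge locally in the Hausdorff sense.

The downward translates of $E$ decrease to a minimizing set $E_+\times\mathbb R$. The set $E_+$ has positive measure, by the density estimate at the points $(x_i,z)$ with $z$ fixed and arbitrarily large. It is contained in $\overline{\mathcal S}$ by Step 1, and it misses $B_1$ by Step 2. By the strong maximum principle, $\partial E_+$ does not touch $\mathcal C$. The uniqueness of the leaves therefore gives $E_+=\{F>c_1\}$ for some $c_1>0$. By symmetry, $E$ misses $\{F<-c_1\}\times\mathbb R$. Hence
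$$\partial E\subset\{|F|\le c_1\}\times\mathbb R .$$

Let $R$ be large. Near $\{r=R\}$, the boundary $\partial E$ lies within $CR^{-2}$ of $\mathbf C$, and $E$ occupies one side of it. By De Giorgi's theorem and elliptic estimates, $\partial E$ is there the graph of a function $u_\infty$ over $\mathbf C$ with $|\nabla u_\infty|\le CR^{-3}$, uniformly in $z$. Since $u_\infty=0$ for $z=0$, we obtain
$$|F|\le C|z|/R\quad\text{on }\partial E\cap\{r=R\}.$$

Let $p=|x'|^2-|x''|^2$ and $\phi=pr$. The function $\phi$ is comparable to $F$. Since $f_i\ge0$ in $\mathcal S$, the convergence of the boundaries gives
$$f_i\ge\theta\phi-o(1)\quad\text{on }\partial(\mathcal S\cap B_R),\qquad\theta=c_2R,\tag{6.3}$$
with $c_2>0$ independent of $R$.

The function $\theta\phi$ is the subsolution of [BDG]. Indeed,
$$\Delta\phi=\frac{11p}r,\qquad|\nabla\phi|^2=4r^4+5p^2,\qquad\nabla^2\phi(\nabla\phi,\nabla\phi)=44pr^3+\frac{10p^3}r,$$
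and therefore
$$(1+\theta^2|\nabla\phi|^2)^{3/2}\mathcal M(\theta\phi)=\frac{11\theta p+45\theta^3p^3}r>0\quad\text{in }\mathcal S .$$

Suppose that, along a subsequence, the minimum of $f_i-\theta\phi$ over $\overline{\mathcal S\cap B_R}$ is at most $-\epsilon<0$. By (6.3) the minimum point is interior. It stays away from $\mathcal C$, because $f_i\ge0$. At this point $\mathcal M(f_i)\ge\mathcal M(\theta\phi)\ge c>0$, which contradicts (6.2). Hence
$$f_i\ge c_2R\,\phi-o(1)\quad\text{in }\mathcal S\cap B_R .$$
At a point with $|x'|=1$ and $x''=0$, this gives $1\ge c_2R$. This is false for large $R$, and local boundedness is proved.

**Step 4. Conclusion.** By Step 3 and (6.2), the $f_i$ are locally bounded in space and time. The interior gradient and curvature estimates for graphs [EH] give local bounds on all derivatives. A subsequence therefore converges locally smoothly to a function $f_\infty$ on $\mathbb R^8$. It is independent of $s$, and $\mathcal M(f_\infty)=0$.

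Finally, $\nabla f_\infty(0)=0$ and $\max_{\overline B_1}|\nabla f_\infty|=1$, so $f_\infty$ is not affine. ∎

## Appendix A. A compactness lemma

We record the standard argument used in Lemmas 4.3 and 5.3.

**Lemma A.1.** *Let $\Gamma$ be a smooth connected minimal hypersurface, properly embedded in an open set $O$. Let $M^i_t$, $s_i\le t\le0$, be smooth, properly embedded flows in $O$ with uniformly bounded area ratios. Assume that:*

(i) *on compact subsets of $O$, the distance from the points of $M^i_t$ to $\Gamma$ tends to $0$ uniformly;*

(ii) *in a fixed open set $O'\subset O$ meeting $\Gamma$, each $M^i_t$ is a single graph over $\Gamma$ with gradient at most $1+o(1)$;*

(iii) *either $s_i=-1$, or $s_i\in[-1,0]$ and $M^i_{s_i}\to\Gamma$ smoothly with multiplicity one.*

*Then $M^i_{t_i}\to\Gamma$ locally smoothly with multiplicity one, for any choice of $t_i\in[\max\{s_i,-\frac12\},0]$.*

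*Proof.* We argue along subsequences. If $t_i-s_i\to0$, the claim follows from (iii), pseudolocality [CY] and interior estimates.

Otherwise the flows converge, on a time interval of positive length before $\lim t_i$, to an integral Brakke flow [Il]. By (i) it is supported in $\Gamma$. For almost every time, its generalized mean curvature exists and is normal [Br]. Its multiplicity thus has zero distributional gradient on $\Gamma$, and is a constant integer. By (ii) this integer lies in $[1,\sqrt2]$, so it equals $1$.

At a small fixed scale, the Gaussian density ratios of $M^i$ are therefore close to $1$ up to time $t_i$. White's local regularity theorem [Wh] gives uniform curvature bounds, and the smooth convergence follows. ∎
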